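\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\let\epsilon=\varepsilon
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cinf}{C^{\infty}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\rcl}{r_{\mathrm{cl}}}

\title{The Spectral Radius of an Open Quantized Cat Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a quantized cat map composed with an arbitrary smooth damping or opening. On the quantized real line, with periodic damping and allowing a small nonlinear perturbation of the map, we determine the spectral radius for almost every $h$. As $h\to0$ outside a null set, it converges to the value given by the classical decay rate. This proves the analogue of the Jakobson--Naud conjecture for this model. On the quantized torus we prove an upper bound along a set of dimensions of density one. For every opening it gives the conjectured value $\lambda^{(\delta-1)/2}$, where $\delta\log\lambda$ is the entropy of the trapped set.
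\end{abstract}
\maketitle

\section{Introduction}

An open quantum map is the quantization of a symplectic map followed by an operator that absorbs part of phase space. Such maps are standard models for chaotic scattering and for damped waves; see the survey by Nonnenmacher \cite{Nonnenmacher}. Their spectral radius gives the slowest rate at which a quantum state can decay. For a cat map cut off to a small neighborhood of its fixed point, Borns-Weil \cite{BW} showed that the eigenvalues are $\lambda^{-k-1/2}+O(h^\infty)$, where $\lambda>1$ is the expansion rate. The spectral radius therefore tends to $\lambda^{-1/2}$. The square of this number is the fraction of classical particles that survive each step.

For a larger cutoff the trapped set is a fractal, and exponentially many trajectories interfere. If the interference produces square root cancellation, the same rule should hold, and the slowest quantum decay rate should equal the classical one. For convex cocompact hyperbolic surfaces this is the conjecture of Jakobson and Naud \cite{JN}. The corresponding classical rate for damped quantum maps was compared with numerical spectra by Nonnenmacher and Schenck \cite{NS}.

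The known upper bounds are weaker. Ignoring all cancellation gives the pressure bound, see Nonnenmacher--Zworski \cite{NZ} and \cite{NS}, which is vacuous for large trapped sets. The fractal uncertainty principle gives a small spectral gap without a pressure condition. This is due to Bourgain--Dyatlov \cite{BD} for surfaces, Dyatlov--Jin \cite{DJin} for baker's maps, Dyatlov--J\'ez\'equel \cite{DJ} for cat maps, and Vacossin \cite{Vacossin} for planar obstacles and nonlinear maps. Recent quantitative results for surfaces include those of Soares \cite{Soares} and Cohen--Dyatlov \cite{CD}; the latter obtain a gap of $\frac1{40}$ where $\frac14$ is conjectured. Dyatlov \cite{Dyatlov} conjectured that a generic dilation improves the uncertainty exponent, and improvements for random alphabets are due to Eswarathasan--Han \cite{EH}. Tsujii \cite{Tsujii} obtained square root cancellation for classical expanding semiflows with a generic roof function.

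In this paper we reach the classical rate. The map and the damping are fixed, and the only parameter in which we discard an exceptional set is the Planck constant. As in \cite{BW}, we treat first the real line and then the torus.

\subsection{The Classical Decay Rate}\label{ss:classical}

Let $M\in\mathrm{SL}(2,\Z)$ have eigenvalues $\lambda,\lambda^{-1}$ with $\lambda>1$. Given a real $V\in\cinf(\R/\Z)$, let $\kappa:\T^2\to\T^2$ be $M$ followed by the shear $(x,\xi)\mapsto(x,\xi+V'(x))$. If $V''$ is small, $\kappa$ is an area-preserving Anosov map. A \emph{damping} is any $\chi\in\cinf(\T^2;\C)$, and it may vanish on open sets. The classical survival rate, normalized as an amplitude, is
\begin{equation}\label{rcl}
\rcl:=\limsup_{n\to\infty}\Big(\int_{\T^2}\prod_{j=0}^{n-1}|\chi\circ\kappa^j|^2\,dx\,d\xi\Big)^{\frac1{2n}}.
\end{equation}
If $\chi$ has no zeros, then $\log\rcl^2$ is the topological pressure of $2\log|\chi|-\log J^u$, where $J^u$ is the unstable Jacobian of $\kappa$; see \cite{BR}.

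For the rest of this subsection let $V=0$. Define the \emph{trapped set} $K=\bigcap_{n\in\Z}M^n(\supp\chi)$, and if it is nonempty write its topological entropy as $\delta\log\lambda$. We call $\chi$ an \emph{opening} if $|\chi|\le1$, $K\neq\emptyset$, and $|\chi|=1$ near $K$. In that case $\rcl=\lambda^{(\delta-1)/2}$. For upper semicontinuous $\varphi:\T^2\to[-\infty,\infty)$, set
\begin{equation*}
P(\varphi):=\max_\mu\Big(H(\mu)+\int\varphi\,d\mu\Big),\qquad P_0(\varphi):=\max_\mu\int\varphi\,d\mu,
\end{equation*}
where $\mu$ ranges over $M$-invariant probability measures and $H(\mu)$ is the entropy. For a function $u$ on $\T^2$ and an interval of integers $I$, we write
\begin{equation*}
u_I:=\prod_{j\in I}u\circ M^{-j},\qquad u_n:=u_{[0,n)}.
\end{equation*}
The following elementary fact is all the dynamics we need on the torus.

\begin{prop}\label{Majorant}
Suppose $s>0$ and $s^2>\lambda^{-1}\exp\big(P(\log|\chi|)+P_0(\log|\chi|)\big)$. Then there are a trigonometric polynomial $f>0$ with $f^2\ge|\chi|$ and a constant $C$ such that $\|f_n\|_{L^\infty}\|f_n\|_{L^2}\le Cs^n$ for all $n$.
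\end{prop}
\begin{proof}
Choose positive trigonometric polynomials $f^{(i)}$ decreasing to $|\chi|^{1/2}$, and let $\varphi_i=2\log f^{(i)}$. Since $M$ is expansive, $H$ is upper semicontinuous \cite[Theorem 8.2]{Walters}. The maxima of a decreasing sequence of upper semicontinuous functions on a compact set converge to the maximum of the limit. Hence $\lambda^{-1}e^{P(\varphi_i)+P_0(\varphi_i)}<s^2$ for some $i$, and we take $f=f^{(i)}$.

Weak limits of orbit averages are invariant, so $\sup f_n^2\le e^{n(P_0(\varphi_i)+o(1))}$. Now cover $\T^2$ by the Bowen balls about a maximal $(n,\epsilon)$-separated set, with $\epsilon$ small. Each has area at most $C\lambda^{-n}$, and $f_n$ varies on it by a bounded factor. The variational principle \cite[Theorem 9.10]{Walters} gives $\int f_n^2\le\lambda^{-n}e^{n(P(\varphi_i)+o(1))}$.
\end{proof}

\subsection{Overview of Theorems and Proofs}\label{ss:thms}

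Regard $\chi$ as a periodic function on $T^*\R$. Let $\Op_h\chi$ be its Weyl quantization and $\wh M$ a metaplectic operator quantizing $M$. The damped quantization of $\kappa$ is
\begin{equation*}
U_h:=\Op_h\chi\;e^{iV(x)/h}\,\wh M:L^2(\R)\to L^2(\R).
\end{equation*}
We denote the spectral radius by $\rho$. Our main result is the following.

\begin{thm}\label{mainL2}
For every $M$ as above there is a $c>0$ with the following property. Let $\|V''\|_{L^\infty}\le c$ and $\chi\in\cinf(\T^2;\C)$. Then there is a continuous function $r:[0,\infty)\to[0,\infty)$ with $r(0)=\rcl$ such that $\rho(U_h)\ge r(h)$ for every $h>0$, and
\begin{equation*}
\rho(U_h)=r(h)\quad\text{for almost every }h>0.
\end{equation*}
In particular, $\rho(U_h)\to\rcl$ as $h\to0$ outside a set of Lebesgue measure zero.
\end{thm}

The function $r(h)$, defined in (\ref{rdef}), is the growth rate of the Hilbert--Schmidt norm per unit cell of $U_h^n$. The null set cannot be dropped from the equality. For instance, if $V=0$ and $h=1/\pi$, then quantization of periodic symbols is multiplicative, so $\rho(U_h)=e^{P_0(\log|\chi|)}$ while $r(h)=\rcl$.

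The quantized torus $H_N$ corresponds to $h=\frac1{2\pi N}$ with $N$ even. These values form a null set, so they need a separate argument.

\begin{thm}\label{mainHN}
Let $\chi\in\cinf(\T^2;\C)$, and write $P=P(\log|\chi|)$ and $P_0=P_0(\log|\chi|)$. There is a set $\mathcal N$ of density one in the even positive integers such that
\begin{equation}\label{torusbound}
\limsup_{\mathcal N\ni N\to\infty}\rho\big(\Op_N\chi\,\wh M_N\big)\le\lambda^{-\frac12}e^{\frac{P+P_0}2}.
\end{equation}
In particular, for every opening the left side is at most $\rcl=\lambda^{\frac{\delta-1}2}$.
\end{thm}

For an opening, the pressure bound is $\lambda^{\delta-1/2}$, which gives a gap only when $\delta<\frac12$. When $\delta=0$, our bound is the leading eigenvalue found in \cite{BW}. For a general damping, (\ref{torusbound}) is at least as strong as both the pressure bound $\lambda^{-1/2}e^P$ and the bound $e^{P_0}$ that follows from Egorov's theorem \cite{Schenck}, since $P_0\le P\le P_0+\log\lambda$.

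Two questions remain open on $H_N$. First, we prove no lower bound there. The operator $U_h$ is not compact, and the lower bound in Theorem \ref{mainL2} does not produce eigenvalues on $H_N$. Second, for a damping that is not an opening, the right side of (\ref{torusbound}) is in general larger than $\rcl$.

We now outline the proofs. Operators with periodic symbols generate a noncommutative torus with a trace $\tau$. We estimate the moments $Z_n=\tau\big((U_h^nU_h^{*n})^q\big)$ for large $q$, normalizing so that the first moment does not grow. The Araki--Lieb--Thirring inequality bounds $Z_{2n}$ by an expression $\tau(ABAB)$, where $A$ depends on $n$ past steps and $B$ on $n$ future steps. A Fourier mode from $i$ steps in the past and one from $j$ steps in the future commute up to a phase of size $h\lambda^{i+j}$. We average $h$ over an interval of length about $\lambda^{-n}$. This hardly changes $A$ or $B$, but it removes all terms with $i+j>n$. In the remaining terms, either $A$ or $B$ has been averaged over half of its time interval, and a H\"older inequality turns this into a gain. The result is, roughly,
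\begin{equation*}
Z_{2n}\ls Z_n^{2-\nu}Z_{n/2}^{\nu},\qquad\nu=\frac1{q-1}.
\end{equation*}
Hence $Z_n$ grows subexponentially, and the operator norm grows no faster than the Hilbert--Schmidt norm. This argument uses no semiclassical approximation, so it is not limited by the Ehrenfest time. The limit $h\to0$ is taken afterwards, in the first moment only.

On the torus we conjugate by an escape function, as in Nonnenmacher--Sj\"ostrand--Zworski \cite{NSZ}. This reduces the problem to two windows of time at distance about $\log_\lambda N$. They generate a four-dimensional noncommutative torus whose parameter depends on $\log_\lambda N$ modulo $1$, and the same moment estimate applies.

The strategy of ruling out excess growth of high moments by comparing scales is inspired by Shmerkin's work on $L^q$ dimensions \cite{Shmerkin}, although we need no inverse theorem. The commutation phases above were used by Narnhofer and Thirring \cite{NT} to show that, for almost every $h$, the trace is the only invariant state of the quantized cat map.

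\section{The Operator on the Real Line}\label{s:L2}

\subsection{Review of Weyl Operators and Noncommutative Tori}\label{ss:review}

We use a setting general enough for both theorems. Write $e(t)=e^{2\pi it}$. Let $L\in\mathrm{GL}(d,\Z)$ act as $\lambda^{\pm1}$ on $E_\pm$, where $\R^d=E_+\oplus E_-$. We decompose $v=v_++v_-$ accordingly and use a norm with $|v|=\max(|v_+|,|v_-|)$. Let $\ell_\pm$ be real linear forms vanishing on $E_\mp$, and define the $L$-invariant form
\begin{equation}\label{omega}
\omega(v,w):=\ell_+(v)\ell_-(w)-\ell_-(v)\ell_+(w).
\end{equation}
For $\theta\in\R$, let $\cA_\theta$ be the von Neumann algebra on $\ell^2(\Z^d)$ generated by the unitaries $T_v\delta_w=e(\theta\omega(v,w)/2)\delta_{v+w}$. They satisfy
\begin{equation}\label{Weyl}
T_vT_w=e\big(\theta\omega(v,w)/2\big)T_{v+w}=e\big(\theta\omega(v,w)\big)T_wT_v.
\end{equation}
For $a=\sum\hat a(v)T_v$, the formula $\tau(a)=\hat a(0)$ defines a faithful normal trace. We write $\|a\|$ for the operator norm, and
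\begin{equation*}
\|a\|_q:=\tau(|a|^q)^{1/q},\qquad|a|_1:=\sum|\hat a(v)|.
\end{equation*}
Thus $\|a\|_2^2=\sum|\hat a(v)|^2$ and $\|a\|_q\le\|a\|\le|a|_1$. The \emph{support} of $a$ means that of $\hat a$.

There are trace-preserving automorphisms $\alpha(T_v)=T_{Lv}$ and, for each real linear form $y$, $\sigma_y(T_v)=e(y(v))T_v$. We call $\sigma_y(a)$ a \emph{translate} of $a$, and note that $\sigma_y\alpha=\alpha\sigma_{y\circ L}$. Finally, put
\begin{equation*}
\cE_\pm(a):=\int_0^1\sigma_{t\ell_\pm}(a)\,dt.
\end{equation*}

\begin{lem}\label{Reps}
Let $\omega_j$ be antisymmetric bilinear forms converging to $\theta\omega$, and let $T^{(j)}_v$ be unitaries on a Hilbert space with $T^{(j)}_vT^{(j)}_w=e(\omega_j(v,w)/2)T^{(j)}_{v+w}$. Set $\pi_j(a)=\sum\hat a(v)T_v^{(j)}$. If $|a|_1,|b|_1<\infty$, then
\begin{equation*}
\limsup_{j\to\infty}\|\pi_j(a)\pi_j(b)\|\le\|ab\|.
\end{equation*}
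In particular, $\|a\|$ bounds the norm of $a$ in every unitary representation of (\ref{Weyl}).
\end{lem}
\begin{proof}
We may assume that $a$ and $b$ have finite support. Let $u=ab$. For an integer $q$, the number $\|\pi_j(a)\pi_j(b)\|^{2q}$ is at most the $\ell^1$ norm of the coefficients of $(uu^*)^q$, computed with $\omega_j$ in place of $\theta\omega$. This converges to $|(uu^*)^q|_1$, which by Cauchy--Schwarz is at most $(Cq)^{d/2}\|u\|^{2q}$. Take roots and let $q\to\infty$.
\end{proof}

The basic example has $d=2$, $L=(M^{-1})^T$, $\omega(v,w)=v_2w_1-v_1w_2$, and $\theta=2\pi h$. This $\omega$ has the form (\ref{omega}) with $\ell_\pm\ne0$. For $e_v(x,\xi)=e(v_1x+v_2\xi)$, the operators
\begin{equation*}
\Op_h(e_v)u(x)=e\big(v_1x+\theta v_1v_2/2\big)u(x+\theta v_2)
\end{equation*}
satisfy (\ref{Weyl}). We identify a smooth symbol $\sum\hat a(v)e_v$ with $\sum\hat a(v)T_v\in\cA_\theta$. The exact Egorov theorem $\wh M\Op_h(a)\wh M^{-1}=\Op_h(a\circ M^{-1})$, see \cite{Zworski}, says that $\wh M$ implements $\alpha$. Moreover,
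\begin{equation}\label{SameNorm}
\|\Op_ha\|_{L^2(\R)\to L^2(\R)}=\|a\|.
\end{equation}
One inequality is Lemma \ref{Reps}. For the other, translates of $a$ have unitarily equivalent quantizations, and averaging over $\T^2$ gives $|\tau(a)|\le\|\Op_ha\|$. Apply this to $(aa^*)^q$ and let $q\to\infty$.

\subsection{Preliminary Inequalities}\label{ss:prelims}

We use two standard facts. The first is the Araki--Lieb--Thirring inequality \cite{Araki}, proved for von Neumann algebras by Kosaki \cite{Kosaki}. We need it in the form
\begin{equation}\label{ALT}
\tau\big((XY)^q\big)\le\tau\big(X^{q/2}Y^{q/2}X^{q/2}Y^{q/2}\big)\qquad(X,Y\ge0,\ q\ge2\text{ an integer}).
\end{equation}
The second is the operator Cauchy--Schwarz inequality
\begin{equation}\label{CS}
\Big(\sum c_jx_j\Big)\Big(\sum c_jx_j\Big)^*\le\Big(\sum|c_j|\Big)\sum|c_j|\,x_jx_j^*\qquad(c_j\in\C),
\end{equation}
which also holds for integrals.

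Fix a Schwartz function $k\ge0$ on $\R$ with $\int k=1$ and $k>0$ on $[-1,1]$, such that $\hat k(s)=\int k(t)e(st)\,dt$ is supported in $[-1,1]$. Let $k_D(t)=Dk(Dt)$, and fix $c_0\in(0,1)$ with $|\hat k|\ge\frac12$ on $[-c_0,c_0]$.

\begin{lem}\label{Average}
Suppose $a\ge0$ has finite support, containing at most $n_0$ points with $|\ell_+(v)|\le1$. Then $\|\cE_+(a)\|\le Cn_0\tau(a)$. The same holds for $\ell_-$ and $\cE_-$.
\end{lem}
\begin{proof}
By positivity $|\hat a(v)|\le\tau(a)$, and
\begin{equation*}
0\le\cE_+(a)\le C\int k(t)\sigma_{t\ell_+}(a)\,dt=C\sum\hat k(\ell_+(v))\hat a(v)T_v.\qedhere
\end{equation*}
\end{proof}

The next inequality passes from an average of $Y$ to an average of a power of $Y$.

\begin{lem}\label{Holder}
Let $S=\int k_D(t)\sigma_{t\ell_+}\,dt$, let $q>2$, and let $\nu=\frac1{q-1}$. For $Y\ge0$,
\begin{equation*}
\|S(Y^{q/2})\|_2^2\le\tau\big((SY)^q\big)^{\nu}\,\tau(Y^q)^{1-\nu}.
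\end{equation*}
\end{lem}
\begin{proof}
Let $X\ge0$ have $\|X\|_2=1$. Left multiplication by $\sigma_{t\ell_+}(Y)$ commutes with right multiplication by $X$ on $L^2(\cA_\theta,\tau)$. Averaging in $t$ their joint spectral measure in the vector $1$, we get a probability measure $\pi$ on $[0,\infty)^2$ with
\begin{equation*}
\int\phi(y)\psi(x)\,d\pi=\tau\big(S(\phi(Y))\psi(X)\big)
\end{equation*}
for continuous $\phi,\psi$. Let $\beta=2(q-1)/q>1$, so that $y^{q/2}x=(yx^\beta)^{1/\beta}(y^q)^{1-1/\beta}$. H\"older's inequality for $\pi$ gives
\begin{equation*}
\tau\big(S(Y^{q/2})X\big)\le\tau\big(S(Y)X^\beta\big)^{1/\beta}\tau(Y^q)^{1-1/\beta}\le\|SY\|_q^{1/\beta}\tau(Y^q)^{1-1/\beta},
\end{equation*}
where we used $\|X^\beta\|_{q/(q-1)}=1$. Take the supremum over $X$ and square, noting that $2/\beta=q\nu$ and $2-2/\beta=1-\nu$.
\end{proof}

We say that a bounded continuous function on $\R$ has \emph{bandwidth} $D$ if its Fourier transform is supported in $[-D,D]$. The following is a version of the Plancherel--P\'olya inequality.

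\begin{lem}\label{PP}
If $W\ge0$ has bandwidth $D$ and $0<p\le1$, then
\begin{equation*}
(k_D*W)(\theta)^p\le4\int Dk\big(D(\theta-t)\big)^pW(t)^p\,dt.
\end{equation*}
\end{lem}
\begin{proof}
The function $u(t)=k_D(\theta-t)W(t)$ is integrable and has bandwidth $2D$, so $\sup u\le4D\int u$. Therefore $\int u\le(4D\int u)^{1-p}\int u^p$, which gives the claim.
\end{proof}

\subsection{Averaging in the Planck Constant}\label{ss:main}

We now prove the estimate behind both theorems. The example to keep in mind is $F_m=g\,\alpha(g)\cdots\alpha^{m-1}(g)$ with $g$ of finite support, for which $F_{2m}=F_m\alpha^m(F_m)$.

\begin{prop}\label{MainEstimate}
Let $\Omega'\Subset\Omega$ be bounded open intervals, $b\ge1$, and $\epsilon>0$. There are $p>0$ and $C$ such that the following holds for every $R\ge2$ and every power of two $n$. For each power of two $m\le n$, let $F_m=F_m(\theta)\in\cA_\theta$ be defined for $\theta\in\R$, and put $\tilde F_m=\alpha^{-m}(F_m^*)$. Assume that:
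\begin{enumerate}
\item[(a)] For all $\theta\in\R$, $|F_m|_1\le b^m$ and $F_m$ is supported in $\{|v_+|\le R\lambda^m,\ |v_-|\le R\}$. Each coefficient $\hat F_m(v)$ has bandwidth $R\lambda^m$ as a function of $\theta$.
\item[(b)] For $2m\le n$ and $\theta\in\Omega$,
\begin{equation*}
F_{2m}=\sum_jc_j(\theta)\,\sigma_{y_j}(F_m)\,\sigma_{y_j'}\alpha^m(F_m),\qquad\sum_j\sup_\Omega|c_j|\le R,
\end{equation*}
where $c_j,y_j,y_j'$ may depend on $m$, and $y_j,y_j'$ do not depend on $\theta$.
\item[(c)] For $\theta\in\Omega$, $\|\cE_+(F_mF_m^*)\|\le R$ and $\|\cE_-(\tilde F_m\tilde F_m^*)\|\le R$.
\end{enumerate}
Then
\begin{equation}\label{MainEstEq}
\Big(\int_{\Omega'}\|F_n(\theta)\|^p\,d\theta\Big)^{1/p}\le R^Ce^{\epsilon n}.
\end{equation}
\end{prop}

The hypotheses are unchanged if $(F_m,L,\ell_+,\ell_-)$ is replaced by $(\tilde F_m,L^{-1},\ell_-,-\ell_+)$. We refer to this as \emph{time reversal}. Fix an even $q\ge4$ with $\lambda^{d/q}\le e^{\epsilon}$, let $\nu=\frac1{q-1}$, and define
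\begin{equation*}
A_m:=(F_mF_m^*)^{q/2},\quad B_m:=(\tilde F_m\tilde F_m^*)^{q/2},\quad Z_m:=\|F_m\|_{2q}^{2q}=\|A_m\|_2^2=\|B_m\|_2^2.
\end{equation*}
In this subsection, $X\ls Y$ means $X\le R^CY$ with $C$ independent of $R$, $m$, $n$, $\theta$, and the family $F$. The first lemma says that if $Z_m$ grows, then little of $A_m$ lies at low frequencies.

\begin{lem}\label{LowFreq}
Let $2\le m\le n$ and $\lambda^{m/2}\le\Xi\ls\lambda^{m/2}$. For $\theta\in\Omega$,
\begin{equation*}
\sum_{|\ell_+(v)|\le\Xi}|\hat A_m(v)|^2+\sum_{|\ell_-(w)|\le\Xi}|\hat B_m(w)|^2\ls Z_m^{1-\nu}Z_{m/2}^{\nu}.
\end{equation*}
\end{lem}
\begin{proof}
By time reversal it is enough to treat the first sum. Let $Y=F_mF_m^*$ and $S=\int k_{\Xi/c_0}(t)\sigma_{t\ell_+}\,dt$. The sum is at most $4\|S(Y^{q/2})\|_2^2$, so by Lemma \ref{Holder} we need only show that $\|SY\|_q\ls Z_{m/2}^{1/q}$.

Write $\sigma^t=\sigma_{t\lambda^{-m/2}\ell_+}$ and $\bar Y=\int_0^1\sigma^t(Y)\,dt$. On the interval $\lambda^{-m/2}[i,i+1]$ we have $k_{\Xi/c_0}\ls\lambda^{m/2}\la i\ra^{-2}$. Hence $0\le SY\ls\sum_{i\in\Z}\la i\ra^{-2}\sigma^i(\bar Y)$, and $\|SY\|_q\ls\|\bar Y\|_q$.

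Let $F=F_{m/2}$. By (b) and (\ref{CS}), it suffices to bound the $q$-norm of $\int_0^1x(t)w(t)x(t)^*\,dt$, where
\begin{equation*}
x(t)=\sigma^t\sigma_y(F),\qquad w(t)=\sigma^t\sigma_{y'}\alpha^{m/2}(FF^*)=\sigma_{y'}\alpha^{m/2}\sigma_{t\ell_+}(FF^*)
\end{equation*}
and $y,y'$ are arbitrary. By (c), $\int_0^1w(t)\,dt\le R$. By (a), $x(t)$ is a finite sum of exponentials in $t$ with frequencies $O(R)$. Thus $x(t)=\int\phi(t-t')x(t')\,dt'$ for a scalar function with $|\phi(t)|\ls\la t\ra^{-2}$. Applying (\ref{CS}) to $x(t)w(t)^{1/2}$ gives
\begin{align*}
\int_0^1x(t)w(t)x(t)^*\,dt&\ls\int\la t'\ra^{-2}x(t')\Big(\int_0^1w(t)\,dt\Big)x(t')^*\,dt'\\
&\ls\int\la t'\ra^{-2}x(t')x(t')^*\,dt'.
\end{align*}
Each $x(t')x(t')^*$ is a translate of $FF^*$, so its $q$-norm is $Z_{m/2}^{1/q}$.
\end{proof}

\begin{lem}\label{Doubling}
Let $\Omega_1\Subset\Omega_2\subseteq\Omega$ be open intervals and $0<p\le1$. For $m\ge2$ with $2m\le n$,
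\begin{equation*}
\|Z_{2m}\|_{L^p(\Omega_1)}\ls1+\|Z_m\|_{L^{2p}(\Omega_2)}^{2-\nu}\|Z_{m/2}\|_{L^{2p}(\Omega_2)}^{\nu},
\end{equation*}
where the implied exponent may also depend on $p,\Omega_1,\Omega_2$.
\end{lem}
\begin{proof}
We have $\|xx'\|_{2q}^{2q}=\tau\big((x^*x\,x'x'^*)^q\big)$. Apply this to a term of (b), then apply $\alpha^{-m}$ and (\ref{ALT}). We get
\begin{equation*}
\|\sigma_{y_j}(F_m)\,\sigma_{y'_j}\alpha^m(F_m)\|_{2q}^{2q}\le Q_j:=\tau(ABAB),
\end{equation*}
where $A$ and $B$ are translates of $A_m$ and $B_m$ by amounts independent of $\theta$. The functions $Q_j$ are defined and nonnegative on all of $\R$. By the triangle and H\"older inequalities,
\begin{equation}\label{ZQ}
Z_{2m}\ls Q:=\sum_j\big(\sup_\Omega|c_j|\big)Q_j\quad\text{on }\Omega.
\end{equation}

We now average $Q_j$ in $\theta$. By (\ref{Weyl}),
\begin{equation}\label{Expansion}
Q_j=\sum_{v+v'=-(w+w')}\hat A(v)\hat B(w)\hat A(v')\hat B(w')\,e\Big(\theta\Big(\omega(w,v')+\frac{\omega(v,v')+\omega(w,w')}2\Big)\Big).
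\end{equation}
Here $A$ is supported where $|v_+|\le qR\lambda^m$ and $|v_-|\le qR$, while $B$ is supported where $|w_+|\le qR$ and $|w_-|\le qR\lambda^m$. This has two consequences. First, $|v+v'|=|w+w'|\le2qR$ in every nonzero term. Second, $\omega(v,v')$, $\omega(w,w')$, and $\ell_+(w)\ell_-(v')$ are all $\ls\lambda^m$ in absolute value.

The form $\omega$ is also $\ls\lambda^m$ on pairs of points in the support of $F_m$, or of $\tilde F_m$. So by (a) the coefficients of $A$ and $B$ have bandwidth $\ls\lambda^m$. Each term of (\ref{Expansion}) is therefore of the form
\begin{equation*}
e\big(-\theta\,\ell_+(v')\ell_-(w)\big)\times(\text{a function of bandwidth }D),\qquad D=R^{C_1}\lambda^m,
\end{equation*}
if $C_1$ is a large enough constant. Convolution with $k_D$ annihilates this term when $|\ell_+(v')\ell_-(w)|>2D$.

Put $\Xi=2\sqrt{2D}$. In each remaining term, $|\ell_+(v')|$ or $|\ell_-(w)|$ is at most $\Xi/2$. If $C_1$ is large, it follows that either $|\ell_+(v)|,|\ell_+(v')|\le\Xi$ or $|\ell_-(w)|,|\ell_-(w')|\le\Xi$. There are $\ls1$ possible values of $v+v'$, and for each we apply Cauchy--Schwarz. This gives $k_D*Q\ls k_D*W$ on $\R$, where
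\begin{equation*}
W:=Z_m\Big(\sum_{|\ell_+(v)|\le\Xi}|\hat A_m(v)|^2+\sum_{|\ell_-(w)|\le\Xi}|\hat B_m(w)|^2\Big).
\end{equation*}
The function $W$ has bandwidth $D$ and is at most $2b^{4qm}$. By Lemma \ref{LowFreq}, $W\ls Z_m^{2-\nu}Z_{m/2}^\nu$ on $\Omega$.

Since $D\ge1$, the integral $\int_{\Omega_1}k_D(\theta-t)\,d\theta$ is bounded below for $t\in\Omega_1$. Using (\ref{ZQ}), concavity of $t\mapsto t^p$, and Lemma \ref{PP}, we obtain
\begin{align*}
\int_{\Omega_1}Z_{2m}^p&\ls\int_{\Omega_1}k_D*Q^p\le\int_{\Omega_1}(k_D*Q)^p\\
&\ls\int_{\Omega_1}\int_\R Dk\big(D(\theta-t)\big)^pW(t)^p\,dt\,d\theta\ls1+\int_{\Omega_2}W^p.
\end{align*}
In the last step, the points $t\notin\Omega_2$ contribute $O(D^{-\infty})b^{4qm}=O(1)$, because $D\ge\lambda^m$. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{MainEstimate}]
Let $\gamma_i=(1-\frac\nu4)^i\,2q\log b$, and fix $i_0$ with $\gamma_{i_0}\le\epsilon$. Choose open intervals $\Omega=\Omega^0\Supset\Omega^1\Supset\dots\Supset\Omega^{i_0}\supseteq\Omega'$. We claim that for $0\le i\le i_0$ and all powers of two $m\le n$,
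\begin{equation}\label{Induction}
\|Z_m\|_{L^{2^{-i}}(\Omega^i)}\ls e^{\gamma_im}.
\end{equation}
If $i=0$ or $m\le2$, this follows from $Z_m\le b^{2qm}$. The step from $i$ to $i+1$ is Lemma \ref{Doubling}, since $(2-\nu)\gamma_im+\nu\gamma_i\frac m2=2m\gamma_{i+1}$.

The support of $A_n$ has $\ls\lambda^{dn}$ points, so
\begin{equation*}
\|F_n\|^q=\|A_n\|\le|A_n|_1\ls\lambda^{dn/2}Z_n^{1/2}.
\end{equation*}
Thus $\|F_n\|\ls e^{\epsilon n/2}Z_n^{1/(2q)}$, and (\ref{Induction}) gives (\ref{MainEstEq}) with $p=2^{1-i_0}q$.
\end{proof}

\subsection{Growth of the Hilbert--Schmidt Norm}\label{ss:HS}

We return to $d=2$ and $\theta=2\pi h$. For $\theta>0$, let $g\in\cA_\theta$ be the product of the elements $\chi$ and $e^{iV/h}$, and let
\begin{equation*}
G_n:=g\,\alpha(g)\cdots\alpha^{n-1}(g).
\end{equation*}
Then $U_h^n=\Op_h(G_n)\wh M^n$, so $\|U_h^n\|=\|G_n\|$ by (\ref{SameNorm}). Consider the operator $\Phi_\theta(a)=g\,\alpha(a)\,g^*$ on $L^2(\cA_\theta,\tau)\simeq\ell^2(\Z^2)$. Conjugation by $T_w$ shifts functions of $x$ by $\theta w_2$, so
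\begin{equation}\label{PhiFormula}
\Phi_\theta(T_v)=\chi\,\phi_{Lv}\,T_{Lv}\,\chi^*,\qquad\phi_w(x):=e\Big(-w_2\int_0^1V'(x+t\theta w_2)\,dt\Big),
\end{equation}
with products taken in $\cA_\theta$. This formula also makes sense at $\theta=0$, where it gives the classical transfer operator $\Phi_0(a)=|\chi|^2\,a\circ\kappa^{-1}$. For all $\theta\ge0$, the norm of $\Phi_\theta$ on $\ell^2$ is at most $|\chi|_1^2$. Define
\begin{equation}\label{rdef}
t_n(\theta):=\tau\big(\Phi_\theta^n(1)\big),\qquad\varrho(\theta):=\limsup_{n\to\infty}t_n(\theta)^{1/n},\qquad r(h):=\varrho(2\pi h)^{1/2}.
\end{equation}
Then $t_n(\theta)=\|G_n\|_2^2$ for $\theta>0$, and $r(0)=\rcl$ because $\kappa$ preserves area.

\begin{prop}\label{Continuity}
There is a $c=c(M)>0$ such that if $\|V''\|_{L^\infty}\le c$, then $\varrho$ is continuous on $[0,\infty)$. Moreover, if $\varrho_1>\varrho(\theta_0)$, then $t_n(\theta)\le C\varrho_1^n$ for all $n$ and all $\theta$ near $\theta_0$.
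\end{prop}
\begin{proof}
We use an anisotropic weight in Fourier space, in the manner of \cite{BT,FR}. Fix $1<\mu<\lambda$ and $\eta>0$ with $\lambda-\eta\ge\mu$ and $\lambda^{-1}+\eta\le\mu^{-1}$.

We first show that for small $c$ the matrix entries of $\Phi_\theta$ satisfy, uniformly in $\theta\ge0$,
\begin{equation}\label{OffDiagonal}
|\Phi_\theta(w,v)|=O\big((1+|v|+|w|)^{-\infty}\big)\qquad\text{if }|w-Lv|\ge\eta|v|.
\end{equation}
By (\ref{PhiFormula}), the entry is bounded by $\sum|\hat\chi(u)|\,|\hat\phi_{Lv}(j)|\,|\hat\chi(u')|$, summed over $u+(j,0)-u'=w-Lv$. The terms in which $|u|$ or $|u'|$ exceeds $\frac13|w-Lv|$ contribute $O(\la w-Lv\ra^{-\infty})$, since $\chi$ is smooth. In the other terms $|(j,0)|\ge\frac13|w-Lv|$, which for small $c$ implies $|j|\ge2c|(Lv)_2|$. The phase in the integral for $\hat\phi_{Lv}(j)$, divided by $2\pi$, then has derivative at least $|j|/2$ in absolute value, and its higher derivatives are $O(|j|)$. Integration by parts gives $\hat\phi_{Lv}(j)=O(\la j\ra^{-\infty})$. Since $|v|+|w|\le C|w-Lv|$, this proves (\ref{OffDiagonal}).

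Let $\iota(v)=\pm\lfloor\log_\mu\max(1,|v|)\rfloor$, with the plus sign if $|v_-|>|v_+|$ and the minus sign otherwise. Then
\begin{equation}\label{Escape}
|v|\ge\mu,\quad|w-Lv|<\eta|v|\qquad\Longrightarrow\qquad\iota(w)<\iota(v).
\end{equation}
Indeed, if $|v_+|\ge|v_-|$, then $|w_+|\ge\mu|v|>|w_-|$. If $|v_-|>|v_+|$, then $\iota(v)\ge1$, and either $\iota(w)\le0$ or $|w|=|w_-|\le|v|/\mu$.

For $\beta>1$, let $\cH_\beta$ be the space with squared norm $\sum\beta^{2\iota(v)}|\hat a(v)|^2$. Let $\Pi_j$ be the coordinate projection onto $\{\iota=j\}$, and write
\begin{equation*}
\Phi_\theta=E_\theta+K_\theta,\qquad E_\theta:=\sum_{i\ge1}\sum_{j\in\Z}\Pi_{j-i}\Phi_\theta\Pi_j.
\end{equation*}
The inner sum has norm at most $\beta^{-i}|\chi|_1^2$ on $\cH_\beta$, so $\|E_\theta\|\le\epsilon_\beta:=|\chi|_1^2/(\beta-1)$. By (\ref{OffDiagonal}) and (\ref{Escape}), the entries of $K_\theta$ decay rapidly, uniformly in $\theta$. The weight and its inverse grow polynomially, and each entry is continuous in $\theta$. Hence on $\cH_\beta$ the family $K_\theta$ is continuous in Hilbert--Schmidt norm, and $E_\theta$ is strongly continuous.

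It follows that the regularized determinant $\det_2\big(1-(z-E_\theta)^{-1}K_\theta\big)$ is holomorphic in $|z|>\epsilon_\beta$ and jointly continuous in $(z,\theta)$. It tends to $1$ as $z\to\infty$, uniformly in $\theta$. Its zeros are the spectrum of $\Phi_\theta$ on $\cH_\beta$ in this region, and they are poles of the resolvent. By Hurwitz's theorem, $\max\big(\rho(\Phi_\theta|_{\cH_\beta}),\epsilon_\beta\big)$ is continuous in $\theta$.

This maximum equals $\max(\varrho(\theta),\epsilon_\beta)$. To see this, note that $\Phi_\theta$ preserves rapidly decreasing sequences, so its powers have the same matrices on $\ell^2$ and on $\cH_\beta$. One entry of $\Phi_\theta^n$ is $t_n$, which gives $\varrho\le\rho(\Phi_\theta|_{\cH_\beta})$. Conversely, for $\theta>0$ every entry satisfies
\begin{equation*}
|\Phi_\theta^n(w,v)|=|\tau(T_w^*G_nT_{L^nv}G_n^*)|\le\|G_n\|_2^2=t_n,
\end{equation*}
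and the same bound is clear for $\theta=0$. So no entry of the resolvent has a pole in $|z|>\max(\varrho,\epsilon_\beta)$.

Letting $\beta\to\infty$ shows that $\varrho$ is continuous. For the last claim, take $\epsilon_\beta<\varrho_1$. For $\theta$ near $\theta_0$ the resolvent is uniformly bounded on $|z|\ge\varrho_1$, and we apply Cauchy's formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainL2}]
The function $r$ is continuous by Proposition \ref{Continuity}. Since $\|U_h^n\|=\|G_n\|\ge\|G_n\|_2$, we have $\rho(U_h)\ge r(h)$ for every $h>0$.

For the upper bound, fix $\theta_0>0$ and $s>\varrho(\theta_0)^{1/2}$. Choose open intervals $\theta_0\in\Omega'\Subset\Omega\Subset(0,\infty)$ such that $\|G_m\|_2\le Cs^m$ on $\Omega$. Let $\zeta\in\cinf_0((0,\infty))$ equal $1$ on $\Omega$, and put $g_1=\zeta(\theta)g/s$. The coefficients $\hat g_1(v)$ belong to $\cinf_0(\R)$, and each of their $\theta$-derivatives is $O(\la v\ra^{-\infty})$.

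Let $\epsilon,\eta>0$, let $n$ be a large power of two, and put $R_0=e^{\eta n}$. Define $g_2$ from $g_1$ by discarding the coefficients with $|v|>R_0$ and applying to the others a smooth frequency cutoff in $\theta$, equal to $1$ on $[-\frac{R_0}2,\frac{R_0}2]$ and supported in $[-R_0,R_0]$. Uniformly in $\theta$, we have $|g_2-g_1|_1=O(R_0^{-\infty})$ and $|g_1|_1,|g_2|_1\le b$, where $b\ge1$ is independent of $\eta$ and $n$. Set $F_m=g_2\,\alpha(g_2)\cdots\alpha^{m-1}(g_2)$. If $n$ is large, then for $m\le n$ and $\theta\in\Omega$,
\begin{equation}\label{Truncation}
|F_m-s^{-m}G_m|_1\le nb^n\,O(R_0^{-\infty})\le1.
\end{equation}

We check the hypotheses of Proposition \ref{MainEstimate} with $R=C_2R_0^2$. The support of $F_m$ consists of sums $\sum_{j<m}L^jv_j$ with $|v_j|\le R_0$. Its coefficients have bandwidth at most
\begin{equation*}
mR_0+CR_0^2\sum_{0\le i<j<m}\lambda^{j-i}\le C_2R_0^2\lambda^m.
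\end{equation*}
This gives (a). Condition (b) holds with a single term. By (\ref{Truncation}), $\tau(F_mF_m^*)=\tau(\tilde F_m\tilde F_m^*)\le C$ on $\Omega$. The support of $F_mF_m^*$ contains $O(R_0^2)$ points with $|\ell_+|\le1$, and likewise for $\tilde F_m\tilde F_m^*$ and $\ell_-$. So (c) follows from Lemma \ref{Average}.

The numbers $p$ and $C$ in (\ref{MainEstEq}) do not depend on $\eta$. We may therefore take $\eta$ so small that $R^C=O(e^{\epsilon n})$. Summing over large powers of two, each with its own truncation,
\begin{equation*}
\sum_n\int_{\Omega'}\big(e^{-3\epsilon n}\|F_n\|\big)^p\,d\theta<\infty.
\end{equation*}
By (\ref{Truncation}), for almost every $\theta\in\Omega'$ we have $\|U_h^n\|\le s^n(e^{3\epsilon n}+1)$ for all large powers of two $n$. Letting $\epsilon\to0$ along a sequence, we get $\rho(U_h)\le s$ almost everywhere on $\Omega'$.

For each rational $s>0$, countably many such intervals cover the open set $\{\theta>0:\varrho(\theta)<s^2\}$. Hence $\rho(U_h)\le r(h)$ almost everywhere.
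\end{proof}

\section{The Operator on the Torus}\label{s:torus}

\subsection{Quantization of the Torus}

From now on $V=0$. Let $N$ be even and $h=\frac1{2\pi N}$. The space $H_N\subset\mathcal S'(\R)$ has as an orthonormal basis the $N$ Dirac combs $N^{-1/2}\sum_{i\in\Z}\delta_{i+j/N}$ with $0\le j<N$. The operators $\Op_h(e_v)$ and $\wh M$ act unitarily on it, and $\Op_N\chi$ and $\wh M_N$ are the restrictions of $\Op_h\chi$ and $\wh M$; see \cite{BDB,DJ}. By Lemma \ref{Reps} and (\ref{SameNorm}), $\|(\Op_N\chi\,\wh M_N)^n\|\le\|G_n\|=\|U_h^n\|$. Therefore
\begin{equation}\label{TorusLine}
\rho\big(\Op_N\chi\,\wh M_N\big)\le\rho(U_h),
\end{equation}
and we may continue to work on $L^2(\R)$.

\subsection{Reduction to Two Time Windows}

We use the Weyl calculus in the classes $S(m)$, where $m$ is an order function. Composition maps $S(m_1)\times S(m_2)$ to $S(m_1m_2)$, and agrees with the product of symbols modulo $hS(m_1m_2)$. Symbols in $S(1)$ give bounded operators. If $a\in S(1)$ and $h$ is small, then $(1+h\Op_ha)^{-1}$ has a symbol in $S(1)$. See Theorems 4.18, 4.23 and 8.3 in \cite{Zworski}. All bounds depend only on finitely many seminorms and on the constants in the definition of an order function.

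\begin{lem}\label{TwoWindows}
Let $f\in\cinf(\T^2)$ satisfy $f>0$ and $f^2\ge|\chi|$. There are $\theta_*>0$ and $C$ with the following property. For each $n$, if $h$ is small enough, $J\ge n$, and $2\pi h\lambda^J\le\theta_*$, then
\begin{equation*}
\rho(U_h)^n\le C\,\big\|\Op_h(f_n)\Op_h(f_n\circ M^{-J})\big\|.
\end{equation*}
\end{lem}
\begin{proof}
We first set up a calculus for each window $[i,i+J)$. Take linear symplectic coordinates $(X,Y)$ in which $M^{-1}=\mathrm{diag}(\lambda,\lambda^{-1})$, and rescale by $X=\lambda^{-i-J}\tilde x$, $Y=\lambda^i\tilde\xi$. This unitarily transforms $\Op_h$ into $\Op_{\tilde h}$, where $\tilde h=h\lambda^J$.

Let $u\in\cinf(\T^2)$ and let $j$ be in the window. In the new variables, all derivatives of positive order of $u\circ M^{-j}$ are $O(d_j)$, where $d_j=\lambda^{j-i-J}+\lambda^{i-j}$. Note that $\sum d_j\le C$. For any subinterval $I$ of the window and any points $z,z'$,
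\begin{equation*}
|\log f_I(z)-\log f_I(z')|\le C\sum_j\min(1,d_j|z-z'|)\le C+C\log\la z-z'\ra.
\end{equation*}
So $f_I^{\pm1}$ are order functions. By the product rule, $f_I^{\pm1}\in S(f_I^{\pm1})$ and $\chi_I\in S(f_I^2)$. All these statements are uniform in $i$, $J$, and $I$. Consequently, if $\theta_*$ is small, $\Lambda_I:=\Op_h(f_I)$ is invertible and the symbol of $\Lambda_I^{-1}$ is uniformly bounded in $S(f_I^{-1})$.

Since $\wh M^n\Lambda_{[0,J)}=\Lambda_{[n,J+n)}\wh M^n$, we can write
\begin{equation}\label{Factorization}
\Lambda_{[0,J)}^{-1}\,U_h^n\,\Lambda_{[0,J)}=R_1\,\Lambda_{[0,n)}\Lambda_{[J,J+n)}\,R_2\,\wh M^n,
\end{equation}
where
\begin{equation*}
R_1=\Lambda_{[0,J)}^{-1}\Op_h(G_n)\Lambda_{[n,J)}\Lambda_{[0,n)}^{-1},\qquad R_2=\Lambda_{[J,J+n)}^{-1}\Lambda_{[n,J)}^{-1}\Lambda_{[n,J+n)}.
\end{equation*}
The factors of $R_2$ belong to the calculus of the window $[n,J+n)$, and their order functions multiply to $1$. Hence $\|R_2\|\le C$.

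For $R_1$ we use the window $[0,J)$, whose rescaling preserves bounds in $S(1)$. The symbol $G_n$ equals $\chi_n\in S(f_n^2)$ up to an error $O_n(h)$ in $S(1)$. The order functions again multiply to $1$, so $\|R_1\|\le C+O_n(h)$. The lemma now follows from (\ref{Factorization}).
\end{proof}

\subsection{The Limiting Algebra}

Suppose that $N,J\to\infty$ with $\lambda^J/N\to\theta$, and let $h=\frac1{2\pi N}$. Write $L^0,\ell^0_\pm$ for the two-dimensional data of Section \ref{ss:review}. For $(v,w)\in\Z^2\times\Z^2$, consider the unitaries $\Op_h(e_{v+(L^0)^Jw})$. We have
\begin{equation*}
\ell^0_\pm\big(v+(L^0)^Jw\big)=\ell^0_\pm(v)+\lambda^{\pm J}\ell_\pm^0(w).
\end{equation*}
So their commutation forms converge to $\theta\omega$, where $\omega$ is given by (\ref{omega}) with
\begin{equation*}
d=4,\qquad L=L^0\oplus L^0,\qquad\ell_+(v,w)=\ell^0_+(w),\qquad\ell_-(v,w)=\ell_-^0(v).
\end{equation*}
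In the rest of the paper, $\cA_\theta$ is the algebra with these data. For $u\in\cinf(\T^2)$, put
\begin{equation*}
u':=\sum\hat u(v)T_{(v,0)},\qquad u'':=\sum\hat u(w)T_{(0,w)}.
\end{equation*}
The form $\omega$ vanishes on each copy of $\Z^2$, so both maps are $*$-homomorphisms for the pointwise product, and $\|u'\|=\|u''\|=\|u\|_{L^\infty}$. Translations along $\ell_+$ fix $u'$, and translations along $\ell_-$ fix $u''$. By Lemma \ref{Reps}, for each fixed $n$,
\begin{equation}\label{LimitNorm}
\limsup\big\|\Op_h(f_n)\Op_h(f_n\circ M^{-J})\big\|\le\|f_n'f_n''\|.
\end{equation}

\begin{prop}\label{Uncertainty}
Let $f>0$ be a trigonometric polynomial with $\|f_n\|_{L^\infty}\|f_n\|_{L^2}\le Cs^n$. Then for almost every $\theta$,
\begin{equation*}
\liminf_{n\to\infty}\|f_n'f_n''\|^{1/n}\le s.
\end{equation*}
\end{prop}
\begin{proof}
Let $\Omega$ be a bounded open interval. We check that $F_m=s^{-m}f_m'f_m''$ satisfies the hypotheses of Proposition \ref{MainEstimate}, with $R$ independent of $n$.

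The function $f_m$ has Fourier support in $\{|v_+|\le C\lambda^m,\ |v_-|\le C\}$, and
\begin{equation*}
\hat F_m(v,w)=s^{-m}\hat f_m(v)\hat f_m(w)\,e\big(-\theta\ell_-^0(v)\ell_+^0(w)/2\big).
\end{equation*}
This gives (a).

For (b), we have $F_{2m}=s^{-2m}f_m'\,\alpha^m(f_m')\,f_m''\,\alpha^m(f_m'')$, and we must exchange the two middle factors. Let $u$ be in the support of $\alpha^m(f'_m)$ and $\tilde u$ in that of $f_m''$. Then
\begin{equation*}
T_uT_{\tilde u}=e(-\theta t_1t_2)\,T_{\tilde u}T_u,\qquad t_1=\lambda^m\ell_-(u),\quad t_2=\lambda^{-m}\ell_+(\tilde u),
\end{equation*}
and $|t_1|,|t_2|\le C_3$ with $C_3$ independent of $m$. Multiplying by a smooth cutoff and expanding in a Fourier series, we have on this square
\begin{equation*}
e(-\theta t_1t_2)=\sum_{j\in\Z^2}c_j(\theta)\,e\Big(\frac{j_1t_1+j_2t_2}{4C_3}\Big),\qquad\sum_j\sup_\Omega|c_j|<\infty.
\end{equation*}
Let $y_j=j_2\lambda^{-m}\ell_+/(4C_3)$ and $y_j'=j_1\lambda^m\ell_-/(4C_3)$. Then
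\begin{equation*}
\alpha^m(f_m')\,f_m''=\sum_jc_j(\theta)\,\sigma_{y_j}(f_m'')\,\sigma_{y_j'}\alpha^m(f_m').
\end{equation*}
Since $\sigma_{y_j}$ fixes $f_m'$ and $\sigma_{y_j'}$ fixes $\alpha^m(f_m'')$, this gives (b).

For (c), we have $\cE_+(F_mF_m^*)=s^{-2m}f_m'\,\cE_+\big((f_m^2)''\big)f_m'$. The support of $(f_m^2)''$ contains a bounded number of points with $|\ell_+|\le1$. By Lemma \ref{Average},
\begin{equation*}
\|\cE_+(F_mF_m^*)\|\le Cs^{-2m}\|f_m\|_{L^\infty}^2\|f_m\|_{L^2}^2\le C.
\end{equation*}
Similarly $\tilde F_m\tilde F_m^*=s^{-2m}\alpha^{-m}\big(f_m''(f_m^2)'f_m''\big)$, and $\cE_-$ acts only on the middle factor. The support of $\alpha^{-m}\big((f_m^2)'\big)$ contains a bounded number of points with $|\ell_-|\le1$, so the same bound holds.

Now (\ref{MainEstEq}) shows that $\sum_n\int_{\Omega'}(e^{-2\epsilon n}\|F_n\|)^p\,d\theta<\infty$, the sum being over powers of two. Since $\epsilon$ and $\Omega'$ are arbitrary, the proposition follows.
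\end{proof}

\begin{proof}[Proof of Theorem \ref{mainHN}]
Let $s_1>s>\lambda^{-1/2}e^{(P+P_0)/2}$. Take $f$ from Proposition \ref{Majorant} and $\theta_*$ from Lemma \ref{TwoWindows}. For large $N$, let $J$ be the largest integer with $\theta_N:=\lambda^J/N\le\theta_*$, so that $\theta_N\in(\theta_*/\lambda,\theta_*]$. We claim that
\begin{equation*}
\mathcal B:=\big\{N:\rho\big(U_{1/(2\pi N)}\big)>s_1\big\}
\end{equation*}
has density zero.

Let $\Theta$ be the compact set of limit points of $\theta_N$ as $N\to\infty$ in $\mathcal B$. If $\theta\in\Theta$, then Lemma \ref{TwoWindows} and (\ref{LimitNorm}) give $s_1^n\le C\|f_n'f_n''\|$ in $\cA_\theta$ for every $n$. By Proposition \ref{Uncertainty}, $\Theta$ has measure zero.

Given $\epsilon>0$, cover $\Theta$ by finitely many open intervals of total length less than $\epsilon$. They contain $\theta_N$ for all large $N\in\mathcal B$. For each $J$, the number of corresponding $N$ with $\theta_N$ in these intervals is at most $C\epsilon\lambda^J+C_\epsilon$. Summing over $J$ shows that $\mathcal B$ has upper density $O(\epsilon)$, which proves the claim.

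Now let $s_1$ decrease to $\lambda^{-1/2}e^{(P+P_0)/2}$ along a sequence. This gives an increasing sequence of sets $\mathcal B$ of density zero. After discarding a long enough initial segment of each, their union still has density zero. Let $\mathcal N$ consist of the even integers outside this union, and apply (\ref{TorusLine}).

Finally, let $\chi$ be an opening. Any invariant measure with $\int\log|\chi|\,d\mu>-\infty$ is supported in $K$, where $|\chi|=1$. Hence $P=\delta\log\lambda$ and $P_0=0$.
\end{proof}

For an opening, this proof and the lower bound in Theorem \ref{mainL2} together show that $\rho(U_{1/(2\pi N)})\to\lambda^{(\delta-1)/2}$ along $\mathcal N$. So no smaller bound can be obtained through (\ref{TorusLine}).

\begin{thebibliography}{99}

\bibitem{Araki} H. Araki, \emph{On an inequality of Lieb and Thirring}, Lett. Math. Phys. 19 (1990), 167--170.

\bibitem{BT} V. Baladi and M. Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier 57 (2007), 127--154.

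\bibitem{BW} Y. Borns-Weil, \emph{The spectrum of an almost maximally open quantized cat map}, arXiv:2203.13898.

\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018), 825--867.

\bibitem{BDB} A. Bouzouina and S. De Bi\`evre, \emph{Equipartition of the eigenfunctions of quantized ergodic maps on the torus}, Comm. Math. Phys. 178 (1996), 83--105.

\bibitem{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975), 181--202.

\bibitem{CD} A. Cohen and S. Dyatlov, \emph{A $1/40$ spectral gap for surfaces with $\delta=1/2$}, arXiv:2609.30261.

\bibitem{Dyatlov} S. Dyatlov, \emph{An introduction to fractal uncertainty principle}, arXiv:1903.02599.

\bibitem{DJ} S. Dyatlov and M. J\'ez\'equel, \emph{Semiclassical measures for higher dimensional quantum cat maps}, arXiv:2108.10463.

\bibitem{DJin} S. Dyatlov and L. Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. 354 (2017), 269--316.

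\bibitem{EH} S. Eswarathasan and X. Han, \emph{Fractal uncertainty principle for discrete Cantor sets with random alphabets}, arXiv:2107.08276.

\bibitem{FR} F. Faure and N. Roy, \emph{Ruelle--Pollicott resonances for real analytic hyperbolic maps}, Nonlinearity 19 (2006), 1233--1252.

\bibitem{JN} D. Jakobson and F. Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. 22 (2012), 352--368.

\bibitem{Kosaki} H. Kosaki, \emph{An inequality of Araki--Lieb--Thirring (von Neumann algebra case)}, Proc. Amer. Math. Soc. 114 (1992), 477--481.

\bibitem{NT} H. Narnhofer and W. Thirring, \emph{$C^*$-dynamical systems that are asymptotically highly anticommutative}, Lett. Math. Phys. 35 (1995), 145--154.

\bibitem{Nonnenmacher} S. Nonnenmacher, \emph{Spectral problems in open quantum chaos}, Nonlinearity 24 (2011), R123--R167.

\bibitem{NS} S. Nonnenmacher and E. Schenck, \emph{Resonance distribution in open quantum chaotic systems}, arXiv:0803.1075.

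\bibitem{NSZ} S. Nonnenmacher, J. Sj\"ostrand, and M. Zworski, \emph{Fractal Weyl law for open quantum chaotic maps}, Ann. of Math. 179 (2014), 179--251.

\bibitem{NZ} S. Nonnenmacher and M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009), 149--233.

\bibitem{Schenck} E. Schenck, \emph{Weyl laws for partially open quantum maps}, arXiv:0811.3134.

\bibitem{Shmerkin} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019), 319--391.

\bibitem{Soares} L. Soares, \emph{Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay}, arXiv:2610.17276.

\bibitem{Tsujii} M. Tsujii, \emph{Decay of correlations in suspension semi-flows of angle-multiplying maps}, Ergodic Theory Dynam. Systems 28 (2008), 291--317.

\bibitem{Vacossin} L. Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, arXiv:2201.08259.

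\bibitem{Walters} P. Walters, \emph{An Introduction to Ergodic Theory}, Graduate Texts in Mathematics 79, Springer, 1982.

\bibitem{Zworski} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
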